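\documentclass[11pt, fleqn]{amsart}
\usepackage{amsfonts, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{notation}{Notation}[section]
\newtheorem{example}{Example}[section]
\newtheorem{conjecture}{Conjecture}[section]

\newcommand{\A}{\mathcal A}
\newcommand{\U}{\mathcal U}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\e}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\IC}{\mathbb C}

\begin{document}

\title[Approximate quantum cellular automata]{Stability of quantum cellular automata on two-dimensional lattices}
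\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{81P68; 46L40, 82B10, 14P10}
\keywords{Quantum cellular automaton, Approximate locality, Local deformation, Invertible subalgebra}

\begin{abstract}
We show that an automorphism of a two-dimensional spin system which preserves locality up to an error $\e$ agrees, up to $C\e$ on every site, with a strictly local quantum cellular automaton.
The constant $C$ and the range of the automaton depend only on the local dimension and the original range.
They do not depend on the size of the system, which may be infinite, and neither ancillas nor translation invariance are needed.
The proof rests on a local deformation lemma, which also shows that a two-dimensional automaton near the identity is a circuit of depth four with gates near the identity.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns automorphisms of two-dimensional spin systems which are local up to a small error, and the problem of rounding them to strictly local ones.

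By a lattice we mean a product $\Lambda = \Lambda_1 \times \Lambda_2$, where each $\Lambda_i$ is $\IZ$ or a circle $\IZ/N_i\IZ$, with the maximum metric.
The closed $t$-neighborhoods of a set $X$ and a point $x$ are denoted by $X^{+t}$ and $x^{+t}$.
A spin system of local dimension $\leq d$ assigns to each $x \in \Lambda$ a matrix algebra $\A_x = M_{d_x}(\IC)$ with $1 \leq d_x \leq d$.
For $X \subset \Lambda$ let $\A_X$ be the $C^*$-algebra $\bigotimes_{x \in X} \A_x$, and let $\A = \A_\Lambda$.
Since $d_x = 1$ is allowed, systems on arbitrary subsets of a lattice are included.

A $*$-automorphism $\alpha$ of $\A$ is called a quantum cellular automaton (QCA) of range $r$ if $\alpha(\A_x) \subset \A_{x^{+r}}$ for all $x$.
Its inverse then has range $r$ as well.
We call a $*$-automorphism $\alpha$ an $(r,\e)$-QCA if
$$\dist\big(\alpha^{\pm 1}(a), \A_{x^{+r}}\big) \leq \e \|a\| \qquad (x \in \Lambda,\ a \in \A_x).$$
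Two maps are compared through their action on single sites:
$$\|\alpha - \beta\|_X = \sup \big\{ \|\alpha(a) - \beta(a)\| \ \big|\ x \in X,\ a \in \A_x,\ \|a\| \leq 1 \big\}.$$

In \cite{GNVW} D.~Gross, V.~Nesme, H.~Vogts and R.\,F.~Werner classified QCAs in dimension one by an index.
M.~Freedman and M.\,B.~Hastings \cite{FH} obtained the classification in dimension two (see \cite{KLH} for the fermionic case).
These theories require strict locality, while physical time evolutions are only approximately local.
This raises the question whether every approximate QCA is close to a strict one.
For a fixed finite system the question is settled by compactness, so the point is to have bounds independent of the size of the system.
D.~Ranard, M.~Walter and F.~Witteveen gave a positive answer on the infinite line \cite{RWW1} and, using a theorem of A.~Kitaev \cite{Ki}, on finite circles \cite{RWW2}.
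To our knowledge no such rounding theorem was known in any dimension greater than one, even for qubits and $r=1$.
Our main result gives one in dimension two, for every fixed local dimension.

\begin{theorem}\label{thm_main}
For any integers $d, r \geq 1$ there exist $R \geq r$ and $C > 0$ with the following property.
Suppose $\A$ is a spin system of local dimension $\leq d$ on a lattice $\Lambda$, and $\alpha$ is an $(r,\e)$-QCA of $\A$.
Then there exists a QCA $\beta$ of $\A$ of range $R$ such that
$$\|\alpha - \beta\|_\Lambda \leq C\e.$$
\end{theorem}

If an error $C\e^\lambda$ with some $\lambda = \lambda(d,r) > 0$ is accepted, then $R$ can be taken to be an absolute multiple of $r$ (Proposition~\ref{prop_power}).

Next we consider the uniqueness of $\beta$.
A layer is an automorphism $\bigotimes_j \Ad w_j$, where the gates $w_j$ are unitaries supported on mutually disjoint sets of bounded diameter.
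A circuit of depth $k$ is a composition of $k$ layers.

\begin{theorem}\label{thm_circuit}
There is an absolute constant $c$, and for any $d, r \geq 1$ there are $\delta_0, C, \lambda > 0$, with the following property.
Suppose $\theta$ is a QCA of range $r$ of a spin system of local dimension $\leq d$ on a lattice $\Lambda$, and $\delta = \|\theta - \id\|_\Lambda \leq \delta_0$.
Then $\theta$ is a circuit of depth four, each of whose gates $w$ is supported on a set of diameter $\leq cr$ and satisfies $\|w - 1\| \leq C\delta^\lambda$.
\end{theorem}

Together, the two theorems extend the invariants of strict QCAs to approximate ones.

\begin{corollary}\label{cor_class}
Let $R$ and $C$ be as in Theorem~\ref{thm_main}. There exists $\e_1 = \e_1(d,r) > 0$ such that the following hold for $(r,\e_1)$-QCAs $\alpha$.
\begin{itemize}
\item[(1)] Any two QCAs of range $R$ within distance $C\e_1$ of $\alpha$ differ by a circuit of depth four with gates of diameter $\leq 2cR$.
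\item[(2)] For $\Lambda = \IZ^2$, their common class modulo circuits is a locally constant function of $\alpha$.
In particular, two QCAs of range $r$ which are joined by a $\|\cdot\|_\Lambda$-continuous path of $(r,\e_1)$-QCAs differ by a circuit.
\end{itemize}
\end{corollary}

\begin{example}
The linear rate in Theorem~\ref{thm_main} is optimal.
Take two qubits $x, y$ at distance greater than $R$, with Pauli matrices $\sigma^1, \sigma^2, \sigma^3$, and let $\alpha = \Ad \exp(i\e\, \sigma^3_x \sigma^3_y/2)$.
This is an $(r,\e)$-QCA, and $\|[\alpha(\sigma^1_x), \sigma^1_y]\| = 2|\sin \e|$.
Hence every QCA of range $R$ has distance at least $|\sin \e|$ from $\alpha$.
\end{example}

\begin{remark}
The bounds of \cite{RWW1, RWW2} in dimension one are independent of $d$, and ours are not.
So Theorem~\ref{thm_main} cannot be combined with unlimited coarse-graining, and it does not classify all automorphisms with decaying tails.
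Its proof also does not extend to dimension three, where the analogue of Proposition~\ref{prop_factor} is expected to fail (cf.\ \cite{HFH, Ha}).
\end{remark}

We leave the following stronger statement open.

\begin{conjecture}
For $r = 1$, the constants $R$ and $C$ in Theorem~\ref{thm_main} can be chosen independently of $d$.
\end{conjecture}

The proof of Theorem~\ref{thm_main} approximates $\alpha$ by strict models on bounded patches and glues these models together.
The gluing uses a deformation lemma (Proposition~\ref{prop_deform}) whose range does not grow with the patch.
It plays the part which the theorem of R.\,D.~Edwards and R.\,C.~Kirby \cite{EK} plays for homeomorphisms.
The device of making local deformations uniform by compactness, and applying them simultaneously on finitely many separated families of patches, is known from that subject \cite{TV, Ya}.

Section 2 collects elementary facts on approximate locality and constructs the local models.
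The deformation lemma is proved in Section 3, and Section 4 contains the proofs of Theorems~\ref{thm_main} and \ref{thm_circuit} and Corollary~\ref{cor_class}.

\section{Preliminaries}

\subsection{Conventions} \mbox{}

Subalgebras and homomorphisms are unital and respect the involution.
A factor means a full matrix algebra, and $L \vee M$ is the algebra generated by $L$ and $M$.
Ranges and radii of neighborhoods are nonnegative integers.
The symbol $\iota$ denotes an inclusion map.

Let $\tau$ be the unique tracial state of $\A$, and $E_X : \A \to \A_X$ the $\tau$-preserving conditional expectation.
It is a contraction, so $\|a - E_X a\| \leq 2 \dist(a, \A_X)$.
For a finite set $F$, the map $E_{\Lambda - F}$ is the average of $\Ad u$ over the unitary group of $\A_F$.
It is the product of the commuting projections $P_x = E_{\Lambda - \{x\}}$ $(x \in F)$.
It follows that
\begin{equation}\label{eq_comm}
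\|a - E_X a\| \leq \sup_u \|[a,u]\|, \qquad \|a - E_{\Lambda - F}\, a\| \leq \sum_{x \in F} \|a - P_x a\|,
\end{equation}
where $u$ runs over the unitaries with finite support in $\Lambda - X$.

Suppose $N$ and $N'$ are factors and $D$ is a subalgebra of $N \otimes N'$.
The support algebra of $D$ in $N$ is generated by the slices $(\id \otimes f)(a)$, where $a \in D$ and $f$ is a linear functional on $N'$ (cf.\ \cite{GNVW}).
Expansion in a basis gives two facts which we use freely.
The algebra $D$ lies in the tensor product of its support algebras in $N$ and $N'$.
An element of $N$ commutes with $D$ if and only if it commutes with the support algebra of $D$ in $N$.

\subsection{Two finite-dimensional lemmas} \mbox{}

\begin{lemma}\label{lemma_split}
Suppose $L_1$ and $L_2$ are commuting subalgebras of a factor $M$, and the tracial state of $M$ satisfies $\tau(a_1a_2) = \tau(a_1)\tau(a_2)$ for $a_i \in L_i$.
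Then $M = N_1 \otimes N_2$ for some factors $N_i \supset L_i$.
\end{lemma}

\begin{proof}
Let $M$ act irreducibly on $H = \IC^n$.
Let $p_i$ and $q_j$ be the minimal central projections of $L_1$ and $L_2$, with $L_1p_i \cong M_{k_i}(\IC)$ and $L_2q_j \cong M_{l_j}(\IC)$.
Then $p_iq_jH \cong \IC^{k_i} \otimes \IC^{m_{ij}} \otimes \IC^{l_j}$, where
$m_{ij} = n\,\tau(p_i)\tau(q_j)/(k_il_j)$.
So $(m_{ij})$ is a matrix of positive integers of rank one.
Its columns are integer multiples of one primitive vector, that is, $m_{ij} = a_ib_j$ with positive integers $a_i$, $b_j$.
Hence
$$H \cong \Big( \bigoplus_i \IC^{k_i} \otimes \IC^{a_i} \Big) \otimes \Big( \bigoplus_j \IC^{b_j} \otimes \IC^{l_j} \Big),$$
where $L_1$ acts on the first tensor factor and $L_2$ on the second.
\end{proof}

The next lemma is a standard form of the {\L}ojasiewicz inequality. We refer to \cite[Chapter 2]{BCR} for semialgebraic sets.

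\begin{lemma}\label{lemma_Loj}
Suppose $f, g : K \to [0,\infty)$ are semialgebraic functions, $g$ is bounded, and $g(z_k) \to 0$ for every sequence with $f(z_k) \to 0$.
Then $g \leq C f^\lambda$ for some $C, \lambda > 0$.
\end{lemma}

\begin{proof}
Let $\omega(\delta) = \sup \{ g(z) \mid f(z) \leq \delta \}$, with $\sup \emptyset = 0$.
By the Tarski--Seidenberg theorem $\omega$ is semialgebraic, so it is given by a Puiseux series for small $\delta > 0$.
Since $\omega(\delta) \to 0$ as $\delta \to 0$, we have $\omega(\delta) \leq C\delta^\lambda$ for small $\delta$.
The remaining values of $\delta$ are covered by enlarging $C$.
\end{proof}

\subsection{Local rules} \mbox{}

\begin{defn}
A rule of range $t$ on a subset $X \subset \Lambda$ is a homomorphism $\gamma : \A_X \to \A$ such that $\gamma(\A_x) \subset \A_{x^{+t}}$ for all $x \in X$.
\end{defn}

A rule amounts to a family of homomorphisms $\A_x \to \A_{x^{+t}}$ $(x \in X)$ with mutually commuting images.
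It is isometric, since $\A_X$ is simple.
We first show that an approximate QCA is close to a rule on each bounded set.

\begin{lemma}\label{lemma_model}
For any $d, r, \rho$ there exist $\e_0, C, \lambda > 0$ such that the following holds for systems of local dimension $\leq d$.
If $\alpha$ is an $(r,\e)$-QCA, $\e \leq \e_0$ and $\diam X \leq \rho$, then there is a rule $\beta$ of range $r$ on $X$ with $\|\alpha - \beta\|_X \leq C\e^\lambda$.
\end{lemma}

\begin{proof}
Let $K$ be the compact semialgebraic set of families $\Phi = (\Phi_x)_{x \in X}$ of unital $*$-preserving linear contractions $\Phi_x : \A_x \to \A_{x^{+r}}$.
Let $f(\Phi)$ be the largest of the norms of the bilinear maps
$$\Phi_x(ab) - \Phi_x(a)\Phi_x(b) \quad (x \in X), \qquad [\Phi_x(a), \Phi_y(b)] \quad (x \neq y).$$
The zeros of $f$ are the rules of range $r$ on $X$.
Let $g(\Phi)$ be the minimum of $1$ and the distance from $\Phi$ to $f^{-1}(0)$.
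Since $K$ is compact and $f$ is continuous, Lemma~\ref{lemma_Loj} gives $g \leq Cf^\lambda$.
The data $(K,f,g)$ depend only on the metric pair $(X^{+r}, X)$ and its local dimensions.
There are finitely many possibilities for these, so $C$ and $\lambda$ depend only on $d, r, \rho$.

The family $\Phi_x = E_{x^{+r}}\,\alpha|_{\A_x}$ satisfies $\|\Phi - \alpha\|_X \leq 2\e$, and hence $f(\Phi) \leq 8\e$.
For small $\e$ we obtain $g(\Phi) \leq C(8\e)^\lambda < 1$, and the assertion follows.
\end{proof}

The following estimate is proved by the usual commutator argument (cf.\ \cite{RWW1}).

\begin{lemma}\label{lemma_multi}
If $\alpha$ is an $(r,\e)$-QCA, $X$ is finite and $a \in \A_X$, then
$$\|\alpha(a) - E_{X^{+r}}\,\alpha(a)\| \leq 4|X|\,\e\,\|a\|.$$
\end{lemma}

\begin{proof}
Let $u$ be a unitary supported outside $X^{+r}$ and put $v = \alpha^{-1}(u)$.
For $x \in X$ and a unitary $b \in \A_x$ we have $\|[v,b]\| = \|[u,\alpha(b)]\| \leq 2\e$.
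By \eqref{eq_comm}, $\|v - E_{\Lambda - X}\,v\| \leq 2|X|\e$.
Thus $\|[u,\alpha(a)]\| = \|[v,a]\| \leq 4|X|\e\|a\|$, and we apply \eqref{eq_comm} again.
\end{proof}

A rule which is close to an approximate QCA is automatically locally surjective.

\begin{lemma}\label{lemma_onto}
Suppose $\alpha$ is an $(r,\e)$-QCA, $\gamma$ is a rule of range $t$ on $X$, $\|\alpha - \gamma\|_X \leq \delta$ and $(2\delta + 4\e)(4t + 2r + 1)^2 < 1$.
Then $\A_x \subset \gamma(\A_{x^{+t}})$ whenever $x^{+(2t+r)} \subset X$.
\end{lemma}

\begin{proof}
Let $e_{ij}$ be matrix units of the factor $\gamma(\A_{x^{+t}})$.
Each $a \in \A_x$ can be written as
\begin{equation}\label{eq_units}
a = \sum_{i,j} e_{ij}\, b_{ij}, \qquad b_{ij} = \sum_k e_{ki}\, a\, e_{jk}.
\end{equation}
The element $b_{ij}$ is supported in $Z = x^{+2t}$.
It commutes with $\gamma(\A_y)$ for $y \in x^{+t}$ by construction.
It also commutes with $\gamma(\A_y)$ for the other $y \in X$, since $a$ and the matrix units do.
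It suffices to show that $b = b_{ij} - \tau(b_{ij})$ vanishes.

Put $v = \alpha^{-1}(b)$ and $F = Z^{+r} \subset X$.
For $y \in F$ and a unitary $u \in \A_y$ we have $\|[v,u]\| = \|[b, \alpha(u) - \gamma(u)]\| \leq 2\delta\|b\|$.
So $\|v - E_{\Lambda - F}\,v\| \leq 2\delta|F|\,\|b\|$.
Lemma~\ref{lemma_multi}, applied to $\alpha^{-1}$, gives $\|v - E_F v\| \leq 4\e|F|\,\|b\|$.
Since $E_{\Lambda - F}E_F\, v = \tau(v) = 0$, we get $\|b\| = \|v\| \leq (2\delta + 4\e)|F|\,\|b\|$. Hence $b = 0$.
\end{proof}

\section{Deformation lemma for local rules}

In this section we extend a rule near the inclusion to a QCA near the identity.
For this we need a local factorization of the commutant of its image.
That invertible subalgebras in dimension one have such factorizations is due to Freedman and Hastings \cite{FH}; see also J.~Haah \cite{Ha}.
We need this result on a grid and without ancillas, and we include a proof in that form.

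\subsection{Cutting an invertible subalgebra} \mbox{}

\begin{notation}\label{notation_B}
Let $\Omega \subset \Lambda$ be finite and let $\A_\Omega = B \otimes B'$ be a decomposition into two factors.
For $x \in \Omega$ let $\fb_x$ and $\fc_x$ be the support algebras of $\A_x$ in $B$ and $B'$.
We assume that $B$ is $q$-invertible for some $q \geq 1$, which means that $\fb_x, \fc_x \subset \A_{x^{+q}}$ for all $x \in \Omega$.
We put
$$\Sigma = \{ x \in \Omega \mid \fb_x \neq \IC \}, \qquad B_S = B \cap \A_S, \qquad B[S] = \bigvee_{x \in S} \fb_x \quad (S \subset \Omega).$$
\end{notation}

Since $\A_x \subset \fb_x \otimes \fc_x$, the algebras $\fb_x$ generate $B$ and the algebras $\fc_x$ generate $B'$. Moreover,
\begin{itemize}
\item[$(\ast)$] an element of $B$ commutes with $\fb_x$ if and only if it commutes with $\A_x$.
\end{itemize}
In particular $B \subset \A_\Sigma$.

\begin{lemma}\label{lemma_far}
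If $S_1, S_2 \subset \Omega$ and $\dist(S_1,S_2) > 2q$, then $B_{S_1 \cup S_2} = B_{S_1} \otimes B_{S_2}$.
\end{lemma}

\begin{proof}
Let $b \in B_{S_1 \cup S_2}$ and let $b_1 \in \A_{S_1}$ be a slice of $b$.
Each set $x^{+q}$ misses $S_1$ or $S_2$.
In the first case $\fc_x$ commutes with $b_1$ because their supports are disjoint.
In the second case $\fc_x$ commutes with $b_1$ because it commutes with $b$, and slicing over $\A_{S_2}$ is a bimodule map over $\A_{\Omega - S_2}$.
So $b_1$ commutes with $B'$, and $b_1 \in B_{S_1}$.
By symmetry $b \in B_{S_1} \otimes B_{S_2}$. The opposite inclusion is clear.
\end{proof}

The next lemma cuts $B$ at a place $T$ where $\Sigma$ looks like a line.

\begin{lemma}\label{lemma_cut}
Suppose $I = I_1 \sqcup T \sqcup I_2 \subset \Sigma$, where $\dist(I_1,I_2) > 4q$ and $\dist(T, \Sigma - I) > 4q$.
Let $W = \Sigma \cap T^{+2q}$.
Then there exist commuting subalgebras $L_1, L_2 \subset B_W$ such that
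\begin{itemize}
\item[(i)] $B[T] \subset L_1 \vee L_2$,
\item[(ii)] $L_1$ commutes with $B[I_2]$, and $L_2$ commutes with $B[I_1]$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $J_i = (\Sigma \cap I_i^{+q}) - I$ and $J = J_1 \cup J_2 = (\Sigma \cap I^{+q}) - I$.
We have $W \subset I$, $\dist(J_1,J_2) > 2q$ and $\dist(J,W) > 2q$.
Choose minimal projections $p_i \in B_{J_i}$ and put $p = p_1p_2 \neq 0$.
By Lemma~\ref{lemma_far}, $pB_Jp = \IC p$.

By $(\ast)$, the projection $p$ commutes with $B[I]$, and the center of $B[I]$ lies in $B_J$.
The center of the quotient $M = B[I]\,p$ is the image of the center of $B[I]$, so it equals $\IC p$.
Thus $M$ is a factor, with unit $p$ and tracial state $\tau(\cdot)/\tau(p)$.
For $a_i \in B[I_i]$ the elements $a_1p_1$ and $a_2p_2$ have disjoint supports, so that
$$\frac{\tau(a_1a_2p)}{\tau(p)} = \frac{\tau(a_1p_1)}{\tau(p_1)} \cdot \frac{\tau(a_2p_2)}{\tau(p_2)} = \frac{\tau(a_1p)}{\tau(p)} \cdot \frac{\tau(a_2p)}{\tau(p)}.$$
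Lemma~\ref{lemma_split} yields $M = N_1 \otimes N_2$ with $B[I_i]\,p \subset N_i$.
Let $\widehat L_i$ be the support algebra of $B[T]\,p$ in $N_i$.

We claim that $\widehat L_i \subset B_W\,p$.
For $x \in I - W$ the algebra $\fb_x\,p$ commutes with $B[T]\,p$ and lies in $N_1$ or $N_2$.
Hence it commutes with both $\widehat L_1$ and $\widehat L_2$.
So every $a \in \widehat L_i$ commutes with $\fb_x$, and by $(\ast)$ with $\A_x$.
As $a$ is supported in $\Sigma \cap I^{+q}$, we obtain $a \in B_{J \cup W} = B_J \otimes B_W$.
Therefore $a = pap \in B_W\,p$, as claimed.

The homomorphism $b \mapsto bp$ is injective on $\A_{\Omega - J}$.
Let $L_i \subset B_W$ be the inverse image of $\widehat L_i$.
Then $L_1$ and $L_2$ commute.
Condition (i) holds since $B[T] \subset B_W$ and $B[T]\,p \subset \widehat L_1 \vee \widehat L_2$.
For (ii), take $a \in L_1$, $x \in I_2$ and $b \in \fb_x$.
If $x \notin W$, then $[a,b] = 0$ by $(\ast)$.
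If $x \in W$, then $[a,b]\,p = 0$ and $[a,b]$ is supported in $T^{+3q}$, which misses $J$. So again $[a,b] = 0$.
The case of $L_2$ is symmetric.
\end{proof}

\subsection{Factorization along a grid} \mbox{}

Assume that each circle among $\Lambda_1, \Lambda_2$ has length at least $3\ell$.
A grid of mesh $\ell$ is given by dividing each $\Lambda_i$ into at least three intervals of lengths in $[\ell, 2\ell]$.
The products of these intervals are the cells.
The grid lines run between the cells, at half-integer coordinates, and they form a graph with vertices and edges.
The lines which bisect the edges perpendicularly are the dual lines.
They bound the dual cells, one around each vertex.

\begin{proposition}\label{prop_factor}
Under Notation~\ref{notation_B}, suppose that every point of $\Sigma$ is within distance $q$ of a line of a grid of mesh $40q$.
Then $B$ is generated by mutually commuting factors, each supported on a set of diameter $\leq 88q$.
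\end{proposition}

\begin{proof}
For an edge $e$ let $u$ be the coordinate along $e$, measured from its midpoint.
Among the points of $\Sigma$ within distance $q$ of $e$, let $I_{e,1}$, $T_e$ and $I_{e,2}$ consist of those with
$$-8q \leq u < -2q, \qquad |u| \leq 2q, \qquad 2q < u \leq 8q$$
respectively.
A point of $\Sigma$ within $4q$ of $T_e$ has $|u| \leq 6q$, and it is farther than $q$ from every grid line except the one containing $e$.
So it belongs to one of these three sets, and Lemma~\ref{lemma_cut} applies to them.
It gives algebras $L_{e,1}$ and $L_{e,2}$.
We attach $L_{e,i}$ to the endpoint of $e$ on the side of $I_{e,i}$.

The union of the sets $T_e$ consists of the points of $\Sigma$ within $2q$ of a dual line.
For a vertex $v$ let $V_v$ be the set of the remaining points of $\Sigma$ in the dual cell of $v$.
Distinct sets $V_v$ are at distance greater than $4q$.
Let $N_v$ be generated by $B[V_v]$ and the algebras attached to $v$.
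It is supported within $4q$ of the dual cell of $v$, hence on a set of diameter $\leq 88q$.
By Lemma~\ref{lemma_cut}\,(i) the algebras $N_v$ generate $B$.

We check that $N_v$ and $N_w$ commute for $v \neq w$.
The algebras $B[V_v]$ and $B[V_w]$ have disjoint supports, and so have $L_{e,i}$ and $L_{e',j}$ for $e \neq e'$.
The algebras $L_{e,1}$ and $L_{e,2}$ commute.
Finally, suppose $L_{e,i}$ is attached to $v$ and $x \in V_w$.
If $x \notin T_e^{+2q}$, then $L_{e,i}$ commutes with $\fb_x$ by $(\ast)$.
Otherwise $x \in I_{e,3-i}$, and we use Lemma~\ref{lemma_cut}\,(ii).

It follows that the center of each $N_v$ is central in $B$. So $N_v$ is a factor.
\end{proof}

\subsection{The deformation lemma} \mbox{}

In the following statement the constants depend on the size $\rho$ of the patch, but the range does not.
This is what makes the inductions in Section 4 possible.

\begin{proposition}\label{prop_deform}
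For any $d, t \geq 1$ and $\rho$ there exist $\delta_0, C, \lambda > 0$ with the following property.
Suppose the local dimension is $\leq d$, each circle among $\Lambda_1, \Lambda_2$ has length $\geq 240t$, and $\diam X \leq \rho$.
Let $\theta$ be a rule of range $t$ on $X^{+200t}$ with $\delta = \|\theta - \iota\|_{X^{+200t}} \leq \delta_0$.
Then there exists a unitary $w \in \A_{X^{+200t}}$ such that
\begin{itemize}
\item[(i)] $\Ad w = \theta$ on $\A_X$, \qquad {\rm (ii)} $\Ad w$ has range $200t$, \qquad {\rm (iii)} $\|w - 1\| \leq C\delta^\lambda$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $q = 2t$ and choose a grid of mesh $40q$.
Let $Y \subset X^{+160t}$ be the union of the cells which meet $X$, and let $\Omega = Y^{+t}$.
Let $K$ be the semialgebraic set of all rules of range $t$ on $Y^{+3t}$.
For $\theta \in K$ let $f(\theta) = \|\theta - \iota\|_{Y^{+3t}}$.
Let $g(\theta)$ be the least value of $\|w - 1\|$ over the unitaries $w \in \A_\Omega$ such that $\Ad w$ has range $200t$ and equals $\theta$ on $\A_Y$.
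If there is no such unitary, we put $g(\theta) = 3$.
These functions are semialgebraic, and there are only finitely many possibilities for $(K,f,g)$ when $d, t, \rho$ are given.
By Lemma~\ref{lemma_Loj} it suffices to prove the following assertion:
every sequence $\theta_k \in K$ with $f(\theta_k) \to 0$ has a subsequence along which $g(\theta_k) \to 0$.

(1) First we factorize the commutant $B_k$ of $\theta_k(\A_Y)$ in $\A_\Omega$.
We apply Lemma~\ref{lemma_onto} with $\alpha = \id$ and $r = 0$.
For large $k$ it shows that $\A_x \subset \theta_k(\A_{x^{+t}})$ for all $x \in \Omega$.
Expand $a \in \A_x$ as in \eqref{eq_units}, now with the matrix units $e_{ij}$ of $\theta_k(\A_{x^{+t} \cap Y})$.
The coefficients $b_{ij}$ lie in $\A_\Omega$ and in $\theta_k(\A_{x^{+t} - Y})$, hence in $B_k$.
All $e_{ij}$ and $b_{ij}$ are supported in $x^{+2t}$.
Thus $B_k$ is $q$-invertible.

If $x^{+t} \subset Y$, then the $b_{ij}$ are scalars.
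So for each point $x$ of the set $\Sigma$ associated with $B_k$, the square $x^{+t}$ meets both $Y$ and its complement, and $x$ is within $t$ of a grid line.
By Proposition~\ref{prop_factor}, $B_k$ is a tensor product of factors $N_{k,j}$ supported on subsets of $\Omega$ of diameter $\leq 176t$.

(2) Next we pass to a limit.
After the trivial factors are discarded, the number of factors is bounded.
Taking a subsequence, we may assume that this number, the sizes $n_j$ of the factors and their supporting sets do not depend on $k$.
Let
$$D = \bigotimes_{x \in Y} \A_x \ \otimes\ \bigotimes_j M_{n_j}(\IC),$$
and denote the tensor factors displayed here by $D_\nu$.
The rule $\theta_k$ and a choice of isomorphisms $M_{n_j}(\IC) \cong N_{k,j}$ define an isomorphism $\psi_k : D \to \A_\Omega$.
It satisfies $\psi_k(D_\nu) \subset \A_{S_\nu}$, where $S_\nu$ is independent of $k$ and $\diam S_\nu \leq 176t$.
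The isomorphisms $D \to \A_\Omega$ form a compact set.
So we may assume that $\psi_k$ converges to an isomorphism $\psi$.
Then $\psi(D_\nu) \subset \A_{S_\nu}$, and $\psi = \iota$ on $\A_Y$.

(3) The automorphisms $\kappa_k = \psi_k\psi^{-1}$ of $\A_\Omega$ converge to the identity, and $\kappa_k = \theta_k$ on $\A_Y$.
For $x \in \Omega$ the algebra $\psi^{-1}(\A_x)$ commutes with every $D_\nu$ such that $x \notin S_\nu$.
It therefore lies in the product of the $D_\nu$ with $x \in S_\nu$.
Hence $\kappa_k(\A_x) \subset \A_{x^{+176t}}$.
Since $\A_\Omega$ is a factor, $\kappa_k = \Ad w_k$ for some unitaries $w_k \to 1$.
This shows that $g(\theta_k) \to 0$.
\end{proof}

\section{Rounding of approximate automata}

\subsection{Division into blocks} \mbox{}

\begin{notation}\label{notation_blocks}
Given $r \geq 1$, we put
$$t_i = 401^i\, r \ \ (0 \leq i \leq 4), \qquad m_4 = 0, \qquad m_{i-1} = m_i + t_i, \qquad s = 2m_0 + 2t_4.$$
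Thus $2s = c_1r$ for an absolute constant $c_1$.
We assume that each circle among $\Lambda_1, \Lambda_2$ has length $\geq c_1r$.
Divide each $\Lambda_j$ into intervals of lengths in $[s,2s]$, using an even number of them on a circle, and color them alternately with two colors.
The products of these intervals are called blocks.
The colors sort them into four families $\U_1, \dots, \U_4$, and distinct blocks of one family are at distance greater than $s$.
Let $Y_i$ be the union of the blocks in $\U_1, \dots, \U_i$, so that $Y_0 = \emptyset$ and $Y_4 = \Lambda$.
\end{notation}

The assumption on the circles costs no generality in the results of this section.
A circle of length $N < c_1r$ can be replaced by $\IZ$, with the given sites placed at $0, \dots, N-1$ and with $d_x = 1$ elsewhere.
An $(r,\e)$-QCA then becomes a $(c_1r,\e)$-QCA.
Distances between the given sites do not decrease, so conclusions on the new lattice hold on the old one.
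This replacement is needed at most twice.

Below, $C$ and $\lambda \leq 1$ denote positive constants which depend only on $d$ and $r$ and may change from line to line.

\begin{proof}[\bf Proof of Theorem~\ref{thm_circuit}]
Starting from $\theta_0 = \theta$, we construct QCAs $\theta_i$ of range $t_i$ such that $\theta_i = \id$ on $\A_{Y_i}$ and $\|\theta_i - \id\|_\Lambda \leq C\delta^\lambda$.

Suppose $\theta_{i-1}$ is given and put $t = t_{i-1}$.
It preserves $\A_{\Lambda - Y_{i-1}}$, the commutant of $\A_{Y_{i-1}}$.
We regard this algebra as a spin system on $\Lambda$ with $d_x = 1$ on $Y_{i-1}$.
In this system we apply Proposition~\ref{prop_deform} to each block $F \in \U_i$, which is possible if $\delta_0$ is small.
We obtain unitaries $w_F$ supported on $F^{+200t} - Y_{i-1}$ with $\|w_F - 1\| \leq C\delta^\lambda$.
Their supports are disjoint, since $s \geq 400t$.
The layer $\kappa_i = \bigotimes_F \Ad w_F$ has range $200t$ and agrees with $\theta_{i-1}$ on $\A_{Y_i}$.
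So $\theta_i = \kappa_i^{-1}\theta_{i-1}$ has range $201t \leq t_i$ and is the identity on $\A_{Y_i}$.
Also $\|\theta_i - \id\|_\Lambda = \|\theta_{i-1} - \kappa_i\|_\Lambda \leq C\delta^\lambda$.

Since $\theta_4 = \id$, we have $\theta = \kappa_1\kappa_2\kappa_3\kappa_4$. The supports of the gates have diameter $\leq 3s$.
\end{proof}

\subsection{Gluing of local rules} \mbox{}

\begin{proposition}\label{prop_power}
There is an absolute constant $c$, and for any $d, r \geq 1$ there are $C, \lambda > 0$, such that every $(r,\e)$-QCA $\alpha$ of a system of local dimension $\leq d$ admits a QCA $\gamma$ of range $cr$ with $\|\alpha - \gamma\|_\Lambda \leq C\e^\lambda$.
\end{proposition}

\begin{proof}
We may assume that $\e$ is small in terms of $d$ and $r$, since otherwise $\gamma = \id$ will do for large $C$.
We work under Notation~\ref{notation_blocks}.
By induction we construct rules $\gamma_i$ of range $t_i$ on $Y_i^{+m_i}$ which are within $C\e^\lambda$ of $\alpha$ on this set.
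For $i = 0$ the set is empty.
Suppose $\gamma_{i-1}$ is given, and write $t = t_{i-1}$, $m = m_i$ and $Y = Y_{i-1}$.

(1) Fix a block $F \in \U_i$.
By Lemma~\ref{lemma_model} there is a rule $\beta$ of range $r$ on $F^{+(m+4t_i)}$ within $C\e^\lambda$ of $\alpha$.
We shall modify it so that it agrees with $\gamma_{i-1}$ on
$$X = Y^{+m} \cap F^{+(m+2t_i)}.$$
The rule $\gamma_{i-1}$ is defined on $X^{+400t}$, since $m + 400t \leq m_{i-1}$.
For $x \in X^{+400t}$ and $z \in x^{+t}$, the set $z^{+3r}$ lies in the domain of $\beta$, since $404t \leq 2t_i$.
Hence Lemma~\ref{lemma_onto}, applied to $\beta$, gives
$$\gamma_{i-1}(\A_x) \subset \A_{x^{+t}} \subset \beta(\A_{x^{+(t+r)}}) \qquad (x \in X^{+400t}).$$
So $\theta = \beta^{-1}\gamma_{i-1}$ is a rule of range $2t$ on $X^{+400t}$.
As $\beta$ is isometric, the distance from $\theta$ to $\iota$ equals the distance from $\gamma_{i-1}$ to $\beta$, which is at most $C\e^\lambda$.

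Proposition~\ref{prop_deform} now gives a unitary $w$ such that $\Ad w = \theta$ on $\A_X$, $\Ad w$ has range $400t$, and $\|w - 1\| \leq C\e^\lambda$.
(If $X$ is empty, take $w = 1$.)
Then $\beta_F = \beta \circ \Ad w$ is a rule of range $400t + r \leq t_i$ on $F^{+(m+2t_i)}$.
It is within $C\e^\lambda$ of $\alpha$, and $\beta_F = \gamma_{i-1}$ on $\A_X$.

(2) We define $\gamma_i$ site by site:
$$\gamma_i|_{\A_x} = \gamma_{i-1}|_{\A_x} \ \ (x \in Y^{+m}), \qquad \gamma_i|_{\A_x} = \beta_F|_{\A_x} \ \ (x \in F^{+m},\ F \in \U_i).$$
The sets $F^{+m}$ $(F \in \U_i)$ are at mutual distance greater than $s - 2m \geq 2t_i$, and $Y^{+m} \cap F^{+m} \subset X$.
So this definition is consistent.

We have to check that the images of distinct sites $x, y$ commute.
If their distance exceeds $2t_i$, the images have disjoint supports.
If both lie in $Y^{+m}$, or both in one $F^{+m}$, the images are taken under a single rule.
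In the remaining case we may assume that $x \in Y^{+m}$, $y \in F^{+m}$ and $x \in y^{+2t_i}$.
Then $x$ lies in the set $X$ of the block $F$, so both images are taken under $\beta_F$.
Thus $\gamma_i$ is a rule, and the induction is complete.

(3) The rule $\gamma = \gamma_4$ is defined on all of $\Lambda$.
By Lemma~\ref{lemma_onto} its image contains every $\A_x$.
So $\gamma$ is a QCA of range $401^4r$.
\end{proof}

\subsection{The linear estimate} \mbox{}

The exponent $\lambda$ is raised to $1$ by a bounded number of Newton steps.

\begin{lemma}\label{lemma_Newton}
For any $d, r, t$ there exist $t'$ and $C'$ such that the following holds for systems of local dimension $\leq d$.
If $\alpha$ is an $(r,\e)$-QCA, $\gamma$ is a QCA of range $t$ and $\delta = \|\alpha - \gamma\|_\Lambda$, then there is a QCA $\gamma'$ of range $t'$ with $\|\alpha - \gamma'\|_\Lambda \leq C'(\delta^2 + \e)$.
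\end{lemma}

\begin{proof}
Put $\theta = \gamma^{-1}\alpha$ and $l = r + t$.
Then $\|\theta - \id\|_\Lambda = \delta$, and $\theta$ maps the unit ball of $\A_x$ to within $\e$ of $\A_{x^{+l}}$.
In this proof $F$ denotes a set of at most $(4l+1)^2$ sites, $a$ denotes an element of norm $\leq 1$, and the implied constants depend only on $d$ and $l$.

(1) Expansion in a product basis shows that $\theta(a) - a = O(\delta)$ for $a \in \A_F$.
Let
$$k_F = \int \theta(u)\,u^*\,du - 1 = O(\delta),$$
where the integral is the average over the unitary group of $\A_F$.
By invariance of the Haar measure, $\theta(a)(1 + k_F) = (1 + k_F)\,a$.
Hence $\theta(a) - a = [k_F,a] + O(\delta^2)$.
Taking adjoints gives the same formula with $-k_F^*$ in place of $k_F$.
So the skew-adjoint element $g_F = (k_F - k_F^*)/2$ satisfies
\begin{equation}\label{eq_der}
\theta(a) - a = [g_F, a] + O(\delta^2) \qquad (a \in \A_F).
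\end{equation}

Let $Q_x = \id - P_x$.
For $x \in F$, the formulas \eqref{eq_der} for $F$ and for $\{x\}$, together with \eqref{eq_comm}, show that $Q_x(g_F - g_{\{x\}}) = O(\delta^2)$.
The element $g_{\{x\}}$ is within $O(\e)$ of $\A_{x^{+l}}$.
Thus $f_x = E_{x^{+l}}\,Q_x\,g_{\{x\}}$ satisfies
\begin{equation}\label{eq_Q}
Q_x\,g_F = f_x + O(\delta^2 + \e) \qquad (x \in F).
\end{equation}

(2) Fix a total order on $\Lambda$ and put
$$h_x = \Big( \prod_{z \in x^{+l},\ z < x} P_z \Big) f_x.$$
This element is skew-adjoint, is supported in $x^{+l}$ and has norm $O(\delta)$.
Let $y \in \Lambda$, $a \in \A_y$ and $F = y^{+2l}$.
We apply the identity
$$\id - \prod_{z \in F} P_z = \sum_{x \in F} \Big( \prod_{z \in F,\ z < x} P_z \Big) Q_x$$
to $g_F$ and take the commutator with $a$.
The left side gives $[g_F,a]$.
On the right side we use \eqref{eq_Q} to replace $Q_xg_F$ by $f_x$.
The resulting terms with $x \notin y^{+l}$ commute with $a$.
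For $x \in y^{+l}$ we have $x^{+l} \subset F$, so the term equals $h_x$.
By \eqref{eq_der},
\begin{equation}\label{eq_Ham}
\theta(a) = a + \sum_{x \in y^{+l}} [h_x, a] + O(\delta^2 + \e).
\end{equation}

(3) Color $\Lambda$ with $(4l+1)^2$ colors so that distinct sites of the same color are at distance greater than $2l$.
For each color the gates $\exp h_x$ form a layer.
Let $\kappa$ be the composition of these layers.
It has range $2l(4l+1)^2$.
Only a bounded number of gates enter into $\kappa(a)$ for $a \in \A_y$, and expanding them gives
$$\kappa(a) = a + \sum_{x \in y^{+l}} [h_x,a] + O(\delta^2).$$
By \eqref{eq_Ham}, $\|\theta - \kappa\|_\Lambda = O(\delta^2 + \e)$.
So $\gamma' = \gamma\kappa$ has the required properties.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm_main}]
We may assume $\e \leq 1$.
Proposition~\ref{prop_power} gives a QCA of range $cr$ within $C\e^\lambda$ of $\alpha$.
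An application of Lemma~\ref{lemma_Newton} turns an error $O(\e^\mu)$ into an error $O(\e^{\min\{2\mu,1\}})$.
We apply it $j$ times, where $2^j\lambda \geq 1$.
The number $j$ depends only on $d$ and $r$, and hence so do the final range and the final constant.
\end{proof}

\begin{proof}[\bf Proof of Corollary~\ref{cor_class}]
Let $\delta_0$ be the constant of Theorem~\ref{thm_circuit} for $d$ and range $2R$, and put $\e_1 = \delta_0/(3C)$.
Suppose $\alpha$ and $\alpha'$ are $(r,\e_1)$-QCAs with $\|\alpha - \alpha'\|_\Lambda \leq C\e_1$.
Let $\beta$ and $\beta'$ be QCAs of range $R$ within $C\e_1$ of $\alpha$ and $\alpha'$ respectively.
Then $\beta^{-1}\beta'$ has range $2R$, and
$\|\beta^{-1}\beta' - \id\|_\Lambda = \|\beta' - \beta\|_\Lambda \leq \delta_0$.
By Theorem~\ref{thm_circuit} it is a circuit of depth four with gates of diameter $\leq 2cR$.
The case $\alpha = \alpha'$ is (1), and the general case gives (2).
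\end{proof}

\end{document}
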